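\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\ZR}{\mathbb{R}}
\newcommand{\ZT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal D}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Id}{{\bf 1}}
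\newcommand{\dist}{{\rm dist}}

\title{On the growth of planar Bochner-Riesz means near order zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the sharp power in the blow-up of the planar Bochner-Riesz means as their order $\la$ tends to zero. For every $4/3<p<4$, the $L^p$ norm is $\la^{-|1/p-1/2|}$ up to a power of $\log(1/\la)$. This determines the critical order of the logarithmic means and the logarithmic growth exponent of circular partial sums in $L^p(\ZT^2)$. The results come from a restricted $L^4$ estimate, which in turn rests on a new weighted $L^2$ inequality.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}

The Bochner-Riesz means of order $\la$ of a Schwartz function $f$ in the plane are
\begin{equation}
T^\la_tf(x)=(2\pi)^{-2}\int_{\ZR^2}\Big(1-\frac{|\xi|^2}{t^2}\Big)_+^\la\wh f(\xi)e^{ix\cdot\xi}\,d\xi .
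\end{equation}
Write $\|m\|_{M_p}$ for the norm on $L^p(\ZR^2)$ of the Fourier multiplier $m$. The $L^p$ norm of $T^\la_t$ does not depend on $t$ and equals $\|m_\la\|_{M_p}$, where $m_\la(\xi)=(1-|\xi|^2)^\la_+$.

Carleson and Sj\"olin \cite{CSj} proved that this norm is finite when $\la>0$ and $4/3\le p\le4$. Fefferman \cite{F71} proved that it is infinite when $\la=0$ and $p\ne2$. Li and Wu \cite{LW} ask for the least regularity that guarantees pointwise convergence, and they show that every $\la>0$ suffices when $5/3\le p\le2$. For both kinds of convergence, such statements do not say how much smoothing is really needed between order zero and positive order. For convergence in norm, this is the following problem.

\begin{question}\label{question}
For $4/3<p<4$, how fast does $\|m_\la\|_{M_p}$ grow as $\la\to0$?
\end{question}

Throughout the paper we put
\[
\al_p=\Big|\frac1p-\frac12\Big| .
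\]
The answer is known for a single annulus. If $\chi_0\in C_c^\infty(-1,1)$ is nonnegative and not identically zero, then
\begin{equation}\label{annulus}
\big\|\chi_0\big(2^k(1-|\xi|^2)\big)\big\|_{M_p}\sim k^{\al_p},\qquad k\ge1,\quad 4/3\le p\le4 .
\end{equation}
The upper bound is due to C\'ordoba \cite{Cor}. The lower bound combines Fefferman's argument with Keich's Besicovitch sets \cite{Kei}; see \cite[Lemma 2.3]{BCRS} and the introduction of \cite{CS}. We will use only the lower bound.

The multiplier $m_\la$ consists in effect of $1/\la$ such annuli. Adding them in $L^4$ and interpolating with $L^2$ gives $\|m_\la\|_{M_p}\lesssim\la^{-5\al_p}$. Carbery and Seeger \cite{CS} recently improved this to $\la^{-4\al_p}$. They also proved that the disc multiplier mollified at scale $\de$ has $M_4$ norm comparable to $\log(1/\de)$. Thus the exponent $4\al_p$ is correct for that multiplier at $p=4$, and interpolation from the $L^4$ norm cannot do better. For $4/3<p<4$, $p\ne2$, the gap between $\al_p$ and $4\al_p$ remained open. We show that the smaller exponent is the true one.

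\begin{theorem}\label{main}
Let $4/3<p<4$. For $0<\la\le1/2$,
\begin{equation}
\la^{-\al_p}\lesssim_p\|m_\la\|_{M_p}\lesssim_p\la^{-\al_p}\Big(\log\frac1\la\Big)^{4\al_p}.
\end{equation}
\end{theorem}

In other words, all the annuli together are hardly worse than the thinnest one, and Besicovitch sets account for the whole power of $1/\la$.

There are two consequences. The first concerns the logarithmic means, with multiplier
\[
\gamma_\be(\xi)=\big(1-\log(1-|\xi|^2)\big)^{-\be}\,\Id_{\{|\xi|<1\}},\qquad\be>0 .
\]
Boundedness of such means was previously known for $\be>4\al_p$ \cite{CS}.

\begin{corollary}\label{log-cor}
Let $4/3<p<4$. Then $\gamma_\be$ is an $L^p$ multiplier if $\be>\al_p$, and it is not if $\be<\al_p$.
\end{corollary}

The second concerns the circular partial sums $S_tf(x)=\sum_{|n|\le t}\wh f(n)e^{in\cdot x}$ on $\ZT^2=\ZR^2/2\pi\ZZ^2$. Let $\om_p(f,\de)=\sup_{|y|\le\de}\|f(\cdot+y)-f\|_p$.

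\begin{corollary}\label{torus-cor}
Let $4/3<p<4$. For $R\ge10$,
\begin{equation}\label{lebesgue}
(\log R)^{\al_p}\lesssim_p\sup_{t\le R}\|S_t\|_{L^p(\ZT^2)\to L^p(\ZT^2)}\lesssim_p(\log R)^{\al_p}(\log\log R)^{4\al_p}.
\end{equation}
The condition $\om_p(f,\de)=O((\log1/\de)^{-\be})$ implies $S_tf\to f$ in $L^p$ if $\be>\al_p$. It does not if $0<\be<\al_p$.
\end{corollary}

All three statements follow from one estimate. Consider multipliers
\begin{equation}\label{class}
m(\xi)=\sum_{k=1}^Na_k\big(2^k(1-|\xi|)\big),\qquad{\rm supp}\,a_k\subset[1/4,1],\quad\|a_k\|_{C^{10}}\le1 .
\end{equation}
Up to a dilation, a constant factor and a harmless smooth term, this class contains the smoothly mollified discs, with $N\sim\log(1/\de)$. By the theorem of Carbery and Seeger, $\|m\|_{M_4}$ can therefore be as large as $N$. Our central result is that the norm is far smaller on indicator functions.

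\begin{theorem}\label{L4}
Let $N\ge2$ and let $m$ be as in \eqref{class}. Then for $f\in L^2\cap L^\infty$,
\begin{equation}\label{L4-esti}
\|m(D)f\|_4\lesssim N^{1/4}\log N\;\|f\|_2^{1/2}\|f\|_\infty^{1/2}.
\end{equation}
Consequently $m(D)$ maps $L^{4,1}$ to $L^4$, and $L^{4/3}$ to $L^{4/3,\infty}$, with norm $O(N^{1/4}\log N)$.
\end{theorem}

\begin{remark}\rm
Our results fall short in two respects. They concern convergence in norm, and we prove no new bound for the maximal operator $\sup_t|T^\la_tf|$ studied in \cite{LW}. Also, we do not know whether the factor $\log N$ in \eqref{L4-esti} is needed. See Section \ref{ending}.
\end{remark}

\subsection{An approach through weighted estimates}

Like Li and Wu \cite{LW}, we reduce an $L^p$ problem to a weighted $L^2$ estimate. Here the weight is itself a wave. It is the intensity of the part of $m(D)f$ whose frequencies are closest to the circle. To allow parabolic rescaling, we work with graphs.

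\begin{definition}
A smooth function $h:\ZR\to\ZR$ is a {\bf phase} if $1\le h''\le2$ and $|h^{(n)}|\le C_n$ for $n\ge3$, where the constants $C_n$ are fixed. We put
\[
\rho(\xi)=\xi_2-h(\xi_1).
\]
A {\bf profile} is a function $b$ supported in $[1/8,2]$ with $\|b\|_{C^6}\le1$. Given profiles $b_0,b_1,\dots$ and a finite set $A$ of nonnegative integers, we put
\[
\mu_A(r)=\sum_{k\in A}b_k(2^kr).
\]
\end{definition}

Note that $|\mu_A|\le5$. Let $M$ be the Hardy-Littlewood maximal operator over discs.

\begin{proposition}\label{weighted}
Let $h$ be a phase with $h(0)=h'(0)=0$, and let $\psi$ be smooth and supported in $\{2\le|\xi_1|\le7\}$. Let $n\ge0$, $A\subset\{0,\dots,n\}$, and
\[
T=\psi(D_1)\,\mu_A(\rho(D)).
\]
Suppose that $v\in L^2(\ZR^2)$ has Fourier support in $\{|\xi_1|\le1/2,\ 0\le\rho(\xi)\le2^{1-n}\}$. If $\La>0$ and $f\in L^2(\ZR^2)$ vanishes on $\{M(|v|^2)>\La\}$, then
\begin{equation}\label{weighted-esti}
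\int|Tf|^2|v|^2\lesssim\La\|f\|_2^2 .
\end{equation}
The implicit constant depends only on $\psi$ and the constants $C_n$ in the definition of a phase.
\end{proposition}

Two features matter. The constant does not depend on the number of annuli in $T$. Moreover, the ordinary maximal operator appears in place of a Kakeya maximal operator. This is possible because $v$ travels transversally to $Tf$.

\subsection{Sketch of the proof of Theorem \ref{L4}}

Normalize $\|f\|_\infty\le1$, and write $u_A$ for the part of $m(D)f$ that comes from the annuli with index in $A$.

We first bisect the set of indices repeatedly. An elementary inequality (Lemma \ref{bisect}) bounds $\|m(D)f\|_4$ in terms of the norms $\|u_Au_B\|_2$, where the block $A$ precedes the block $B$. Thus $u_B$ is concentrated closer to the circle than $u_A$, as Proposition \ref{weighted} requires.

Next we split $u_Au_B$ according to the angle between the two factors. There are $O(N)$ dyadic angles, and the pieces are almost orthogonal. After rescaling, each angle is handled by Proposition \ref{weighted}. Since $f$ is bounded, only $O(\log N)$ values of $\La$ are significant. Up to small errors this gives (Proposition \ref{blocks})
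\[
\|u_Au_B\|_2^2\lesssim N(\log N)^2\|u_B\|_2^2 .
\]
The right side can be summed over disjoint blocks by Plancherel's theorem. Hence the factor $N$ is paid only once, for the angles, while the annuli cost only powers of $\log N$.

\subsection{Further discussion of the method}

Several ingredients are classical. The orthogonality of products goes back to Fefferman \cite{F73}. Its organization by angular separation follows Seeger \cite{See} and Tao, Vargas and Vega \cite{TVV}, and a similar decomposition is used in \cite{CS}. The bisection is borrowed from the proof of the Rademacher-Menshov inequality. The proof of Proposition \ref{weighted} follows the Calder\'on-Zygmund scheme of Fefferman \cite{F70} and Christ \cite{Chr}, with a bilinear estimate in the role of the $L^2$ restriction theorem. Restricted estimates at the endpoint appear in Chanillo's work on radial functions \cite{Cha}. For related directional square functions, the exponent $\al_p$ was obtained by Accomazzo, Di Plinio, Hagelstein, Parissis and Roncal \cite{ADHPR}.

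\bigskip

\noindent{\bf Notation:} $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. Constants never depend on $N$, $\la$ or $R$. Points of the plane are written $z=(x,s)$, and $D=(D_1,D_2)=-i(\partial_x,\partial_s)$. For an interval $I$, we write $c_I$ for its center and $CI$ for its concentric dilate.

\section{Whitney squares and the weighted $L^2$ estimate}

In this section we prove Proposition \ref{weighted}, and we keep its notation. Put
\[
\mu=\mu_A,\qquad G=Tf,\qquad L=\rho(D),\qquad\Om=\{M(|v|^2)>\La\}.
\]
The set $\Om$ is open and has finite measure. Since $\mu$ is bounded and supported in $[0,2]$,
\begin{equation}\label{trivial}
\|G\|_2+\|LG\|_2\lesssim\|f\|_2 .
\end{equation}

\subsection{Two facts about free waves}

Choose a smooth $\wt\psi$ supported in $\{1\le|\xi_1|\le8\}$ and equal to $1$ on the support of $\psi$. For $\phi\in L^2(\ZR)$ define
\[
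E(s)\phi=\wt\psi(D_1)e^{ish(D_1)}\phi .
\]
Let $\Psi_s$ be the kernel of $\psi(D_1)e^{ish(D_1)}$, and let $\wt\Psi_s$ be the kernel of $E(s)$. We have $|h'|\le16$ on $[-8,8]$, so integration by parts gives
\begin{equation}\label{speed}
|\Psi_s(x)|+|\wt\Psi_s(x)|\lesssim(1+|x|)^{-100}\qquad\text{if }|x|\ge32|s| .
\end{equation}
The second fact is the standard bilinear estimate.

\begin{lemma}\label{bilinear}
If $w\in L^2(\ZR^2)$ has Fourier support in $\{|\xi_1|\le3/4,\ |\rho(\xi)|\le\e\}$, then
\[
\iint|E(s)\phi(x)|^2|w(x,s)|^2\,dx\,ds\lesssim\e\|\phi\|_2^2\|w\|_2^2 .
\]
\end{lemma}

\begin{proof}
Consider the map $(\eta,\eta')\mapsto(\eta+\eta',h(\eta)+h(\eta'))$ for $1\le|\eta|\le8$ and $|\eta'|\le3/4$. It is at most two-to-one by convexity, and its Jacobian is $|h'(\eta)-h'(\eta')|\ge1/4$. If $\wh{\phi'}$ is supported in $[-3/4,3/4]$, a change of variables and Plancherel's theorem therefore give
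\[
\big\|E(s)\phi\cdot e^{ish(D_1)}\phi'\big\|_{L^2(dx\,ds)}\lesssim\|\phi\|_2\|\phi'\|_2 .
\]
Now write $w(\cdot,s)=\int_{-\e}^{\e}e^{isr}e^{ish(D_1)}w_r\,dr$, where $\wh{w_r}(\eta)=(2\pi)^{-1}\wh w(\eta,h(\eta)+r)$. Then $\int\|w_r\|_2^2\,dr\sim\|w\|_2^2$. The lemma follows from the inequalities of Minkowski and Cauchy-Schwarz.
\end{proof}

\subsection{An estimate on a single square}

Partition $\Om$ into the maximal dyadic squares $Q$ with $\dist(Q,\Om^c)\ge1000\,\ell(Q)$, where $\ell(Q)$ is the side length. By maximality, $\dist(Q,\Om^c)\le2003\,\ell(Q)$.

If $r\ge1$ and $\dist(z,\Om^c)\lesssim r$, the definition of $\Om$ gives
\begin{equation}\label{average}
\int|v(z')|^2\Big(1+\frac{|z-z'|}{r}\Big)^{-3}dz'\lesssim\La r^2 .
\end{equation}
The Fourier support of $v$ lies in a fixed disc, so $|v(z)|^2$ is dominated by the left side with $r=1$. Thus $|v|^2\lesssim\La$ on $\Om^c$ and on all squares with $\ell(Q)<1$. By \eqref{trivial}, this region contributes $O(\La\|f\|_2^2)$ to \eqref{weighted-esti}.

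From now on we consider only squares $Q=I\times J$ with $\ell=\ell(Q)\ge1$. Define
\[
Q^*=100I\times J,\qquad\ka(\ell)=1+2^{-n}\ell,\qquad
W_Q(x,s)=\Id_{Q^*}(x,s)+\frac{\Id_J(s)\Id_{\ZR\setminus100I}(x)}{|x-c_I|^{50}} .
\]
Every point of $Q^*$ is at distance between $900\ell$ and $2100\ell$ from $\Om^c$. Hence the rectangles $Q^*$ have bounded overlap.

\begin{lemma}\label{square}
For each such square,
\[
\int_Q|G|^2|v|^2\lesssim\La\,\ka(\ell)\int\big(|G|^2+\ell^2|LG|^2\big)W_Q .
\]
\end{lemma}

\begin{proof}
We claim that for $s'\in J$ and $\phi\in L^2(\ZR)$,
\begin{equation}\label{free}
\iint_Q|E(s-s')\phi(x)|^2|v(x,s)|^2\,dx\,ds\lesssim\La\,\ell\,\ka(\ell)\int|\phi(x)|^2W_Q(x,s')\,dx .
\end{equation}
Split $\phi$ into its restrictions to $100I$ and to the complement.

For the first part, fix a Schwartz function $\zeta$ with $|\zeta|\ge1$ on $[-1/2,1/2]^2$ and with Fourier support in $B(0,1/4)$. Let $w(z)=v(z)\zeta((z-z_Q)/\ell)$, where $z_Q$ is the center of $Q$. Then $\|w\|_2^2\lesssim\La\ell^2$ by \eqref{average}. Lemma \ref{bilinear} applies to $w$ with $\e\lesssim2^{-n}+\ell^{-1}=\ka(\ell)/\ell$, and it gives the required bound.

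For the second part, \eqref{speed} and Cauchy-Schwarz show that on $Q$,
\[
\big|E(s-s')(\phi\Id_{\ZR\setminus100I})(x)\big|^2\lesssim\int_{\ZR\setminus100I}\frac{|\phi(y)|^2}{|y-c_I|^{100}}\,dy .
\]
Since $\int_Q|v|^2\lesssim\La\ell^2$, this proves \eqref{free}.

The function $G$ satisfies $\partial_sG=ih(D_1)G+iLG$ and $G=\wt\psi(D_1)G$. By Duhamel's formula, for $s,s_0\in J$,
\[
|G(\cdot,s)|\le|E(s-s_0)G(\cdot,s_0)|+\int_J|E(s-s')LG(\cdot,s')|\,ds' .
\]
Multiply by $|v|$, take the $L^2(Q)$ norm, and apply \eqref{free}. Cauchy-Schwarz in $s'$ gives
\[
\int_Q|G|^2|v|^2\lesssim\La\ka(\ell)\Big(\ell\int|G(x,s_0)|^2W_Q(x,s_0)\,dx+\ell^2\int|LG|^2W_Q\Big).
\]
Averaging over $s_0\in J$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{weighted}}

We sum Lemma \ref{square} over $Q$. Consider first the second term of $W_Q$. On its support, $\ka(\ell)\ell^2|x-c_I|^{-50}\lesssim|x-c_I|^{-40}$. For fixed $s$, the squares with $s\in J$ have disjoint bases $I$ of length at least $1$. The sum of these weights is therefore bounded, and \eqref{trivial} handles this term. It remains to prove
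\begin{equation}\label{remains}
\sum_Q\ka(\ell(Q))\int_{Q^*}\big(|G|^2+\ell(Q)^2|LG|^2\big)\lesssim\|f\|_2^2 .
\end{equation}
This is where we use that $f$ vanishes on $\Om$.

The kernel of $T$ is $\check\mu(s)\Psi_s(x)$, where $\check\mu$ is the inverse Fourier transform of $\mu$. For $0\le\nu\le2$, the bounds on the profiles give
\begin{equation}\label{kernel}
|\check\mu^{(\nu)}(s)|\lesssim\sum_{k=0}^n2^{-k(1+\nu)}(1+2^{-k}|s|)^{-6}\lesssim(1+|s|)^{-1-\nu}(1+2^{-n}|s|)^{-2}.
\end{equation}
Fix a smooth $\eta$ supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. For $j\ge0$ write $G=G_j+R_j$, where $R_j$ is the convolution of $f$ with $\check\mu(s)\eta(2^{-j}s)\Psi_s(x)$. Then $G_j=\psi(D_1)\mu^j(L)f$, where $\mu^j$ is the Fourier transform of $\check\mu(s)(1-\eta(2^{-j}s))$.

\smallskip

\noindent{\bf The terms $R_j$.} The function $LR_j$ is the convolution of $f$ with
\[
-i\,\partial_s\big(\check\mu(s)\eta(2^{-j}s)\big)\Psi_s(x).
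\]
So the kernels of both $R_j$ and $LR_j$ are supported in $|s|\le2^j$. Suppose $\ell(Q)=2^j$, $(x,s)\in Q^*$, $(x',s')\notin\Om$ and $|s-s'|\le2^j$. Then $|x-x'|\ge800\cdot2^j$. By \eqref{speed},
\[
|R_j|+|LR_j|\lesssim2^{-50j}Mf\qquad\text{on }Q^* .
\]
Since $\ka(2^j)\le2^{j+1}$ and the $Q^*$ have bounded overlap, these terms contribute $O(\|f\|_2^2)$ to \eqref{remains}.

\smallskip

\noindent{\bf The terms $G_j$.} We claim that
\begin{equation}\label{multiplier}
|\mu^j(r)|\lesssim\ka(2^j)^{-2}(1+2^j|r|)^{-2}.
\end{equation}
For $j\le n$ we have $|\mu^j|\lesssim\|\mu\|_\infty\lesssim1$, because $\mu-\mu^j$ is the convolution of $\mu$ with a function of bounded $L^1$ norm. For $j>n$, integrating \eqref{kernel} over $|s|\ge2^{j-1}$ gives $|\mu^j|\lesssim\ka(2^j)^{-2}$. For all $j$, two integrations by parts and \eqref{kernel} give $r^2|\mu^j(r)|\lesssim4^{-j}\ka(2^j)^{-2}$. This proves \eqref{multiplier}.

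By Plancherel's theorem,
\[
\sum_{j\ge0}\ka(2^j)4^j\|LG_j\|_2^2\lesssim\|f\|_2^2\,\sup_r\sum_{j\ge0}\frac{(2^jr)^2}{(1+2^j|r|)^4}\lesssim\|f\|_2^2
\]
and
\[
\sum_{j>n}\ka(2^j)\|G_j\|_2^2\lesssim\sum_{j>n}2^{-3(j-n)}\|f\|_2^2\lesssim\|f\|_2^2 .
\]
These bounds cover all of \eqref{remains} except the term $|G|^2$ on squares with $\ell(Q)\le2^n$. There $\ka\le2$, and bounded overlap together with \eqref{trivial} suffices. This proves \eqref{remains} and the proposition. \qed

\subsection{Bounded functions}

We will use the proposition in the following form.

\begin{corollary}\label{bounded}
Let $T$ and $v$ be as in Proposition \ref{weighted}. If $f\in L^2$, $\|f\|_\infty\lesssim1$ and $\Ga\ge2$, then
\begin{equation}\label{bounded-esti}
\|v\,Tf\|_2^2\lesssim(\log\Ga)^2\|v\|_2^2+\Ga^{-2}\big(\|f\|_2^2+\|v\|_4^4\big).
\end{equation}
\end{corollary}

\begin{proof}
Let $\La_i=2^i\Ga^{-2}$. Let $f_0$ be the restriction of $f$ to $\{M(|v|^2)\le\La_0\}$. For $i\ge1$, let $f_i$ be its restriction to $\{\La_{i-1}<M(|v|^2)\le\La_i\}$. By Proposition \ref{weighted},
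\[
\|v\,Tf\|_2\lesssim\Ga^{-1}\|f\|_2+\sum_{i\ge1}\La_i^{1/2}\|f_i\|_2 .
\]
The weak $L^1$ and $L^2$ bounds for $M$ give
\[
\La_i\|f_i\|_2^2\lesssim\La_i\big|\{M(|v|^2)>\La_{i-1}\}\big|\lesssim\min\big(\|v\|_2^2,\ \La_i^{-1}\|v\|_4^4\big).
\]
Use the first bound for the $O(\log\Ga)$ indices with $\La_i\le\Ga^2$, and the second for the rest.
\end{proof}

\section{Examining the multiplier: First reductions}

\subsection{Reduction to a model operator}

Fix a phase $h$, profiles $b_k$, and a power of two $N\ge2$. Let $f\in L^2(\ZR^2)$ satisfy
\begin{equation}\label{standing}
\|f\|_\infty\le1,\qquad{\rm supp}\,\wh f\subset\{|\xi_1|\le1/4\}.
\end{equation}
For $A\subset\{0,\dots,N-1\}$ put
\[
u_A=\mu_A(\rho(D))f,\qquad u=u_{\{0,\dots,N-1\}} .
\]
These functions are in $L^2$ and have compact Fourier support, so they are in $L^4$.

\begin{theorem}\label{model}
Under these assumptions, $\|u\|_4^2\lesssim N^{1/2}(\log N)^2\|f\|_2$.
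\end{theorem}

\begin{proof}[Proof that Theorem \ref{model} implies Theorem \ref{L4}]
The terms of \eqref{class} with $k\le10$ have kernels of bounded $L^1$ norm and may be discarded. By a smooth partition of unity and a rotation, we may multiply the other terms by a cutoff $\chi$ supported in the disc of radius $1/10$ about $(0,-1)$.

Choose a phase $h$ equal to $-\sqrt{1-\xi_1^2}$ on $[-1/5,1/5]$. On the support of $\chi$ we have $1-|\xi|=\rho\,q(\xi_1,\rho)$, with $q$ smooth and $1/2\le q\le2$. Therefore
\[
\chi(\xi)\,a_k\big(2^k(1-|\xi|)\big)=B_k(\xi_1,2^k\rho(\xi)),
\]
where the $B_k$ are supported in $[-1/10,1/10]\times[1/8,2]$ and uniformly bounded in $C^{10}$. Expand them in Fourier series in the first variable:
\[
B_k(\xi_1,r)=\chi_1(\xi_1)\sum_{\nu\in\ZZ}e^{i\nu\xi_1}B_{k,\nu}(r).
\]
Here $\chi_1$ is a fixed cutoff supported in $[-1/5,1/5]$, and each $B_{k,\nu}$ is $O((1+|\nu|)^{-2})$ times a profile.

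The operators $\chi_1(D_1)e^{i\nu D_1}$ are uniformly bounded on $L^2$ and $L^\infty$. For each $\nu$, apply Theorem \ref{model} to a suitable multiple of $\chi_1(D_1)e^{i\nu D_1}f$, with $N$ replaced by the next larger power of two. Summing in $\nu$ gives \eqref{L4-esti}.

In particular, $\|m(D)f\|_4\lesssim N^{1/4}\log N\,|F|^{1/4}$ whenever $|f|\le\Id_F$. This is the $L^{4,1}\to L^4$ bound, and the weak type bound follows by duality.
\end{proof}

\subsection{A bisection inequality for fourth powers}

For $0\le l\le\log_2N$, partition $\{0,\dots,N-1\}$ into blocks $K$ of $2^l$ consecutive integers. If $l\ge1$, let $K^-$ and $K^+$ be the lower and upper halves of $K$. Define
\[
Y_l=\Big(\sum_{\#K=2^l}\|u_K\|_4^4\Big)^{1/2},\qquad
X_l=\Big(\sum_{\#K=2^l}\|u_{K^-}u_{K^+}\|_2^2\Big)^{1/2}.
\]
Thus $Y_{\log_2N}=\|u\|_4^2$.

\begin{lemma}\label{bisect}
For $l\ge1$ we have $Y_l\le Y_{l-1}+4X_l$.
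\end{lemma}

\begin{proof}
We have $u_K^2=(u_{K^-}^2+u_{K^+}^2)+2u_{K^-}u_{K^+}$, and
\[
\|u_{K^-}^2+u_{K^+}^2\|_2^2\le\|u_{K^-}\|_4^4+\|u_{K^+}\|_4^4+2\|u_{K^-}u_{K^+}\|_2^2 .
\]
The triangle inequality in $\ell^2(L^2)$ gives $Y_l\le(Y_{l-1}^2+2X_l^2)^{1/2}+2X_l$.
\end{proof}

The point is that $Y_{l-1}$ has coefficient exactly $1$, so the lemma can be iterated $\log_2N$ times.

\section{Studying the model operator: Products of two blocks}

We keep the assumptions \eqref{standing}. This section is devoted to the following estimate.

\begin{proposition}\label{blocks}
Let $A,B\subset\{0,\dots,N-1\}$ be nonempty, with $\max A\le\min B$. For every $\Ga\ge2$,
\begin{equation}\label{blocks-esti}
\|u_Au_B\|_2^2\lesssim N\Big((\log\Ga)^2\|u_B\|_2^2+\Ga^{-2}\|f\|_2^2+\Ga^{-2}\|u_B\|_4^4\Big).
\end{equation}
\end{proposition}

\subsection{Decomposition by angle}

Let $\cD_j$ be the partition of $\si_0=[-1/2,1/2)$ into half-open intervals of length $2^{-j}$. For $\si\in\cD_j$ with $j\ge1$, let $\si'\in\cD_{j-1}$ be its parent. Fix a smooth $\vp$ supported in $[-3,3]$ and equal to $1$ on $[-2,2]$. For $\si\in\cD_j$ put
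\[
\vp_\si(\xi_1)=\vp\big(2^j(\xi_1-c_\si)\big),\qquad
\Phi_\si(\xi)=\vp_\si(\xi_1)\,\mu_{A\cap[2j,\infty)}(\rho(\xi)),\qquad
v_\si=\Id_\si(D_1)u_B .
\]

The sum $\sum_{\si\in\cD_j}\Phi_\si(D)f\cdot v_\si$ equals $u_Au_B$ when $j=0$, and it vanishes when $j=N$. Each $v_\si$ is the sum of the functions attached to the two children of $\si$. Telescoping in $j$ therefore gives
\begin{equation}\label{telescope}
u_Au_B=\sum_{j=1}^N\sum_{\si\in\cD_j}\big(P_\si f+T_\si f\big)v_\si ,
\end{equation}
where $P_\si+T_\si=(\Phi_{\si'}-\Phi_\si)(D)$ and
\begin{align*}
P_\si&=\vp_{\si'}(D_1)\,\mu_{A\cap\{2j-2,\,2j-1\}}(\rho(D)),\\
T_\si&=(\vp_{\si'}-\vp_\si)(D_1)\,\mu_{A\cap[2j,\infty)}(\rho(D)).
\end{align*}
The function $\vp_{\si'}$ is supported in $\{2^j|\xi_1-c_\si|\le7\}$, and $\vp_{\si'}-\vp_\si$ is supported in $\{2\le2^j|\xi_1-c_\si|\le7\}$.

\begin{lemma}\label{orthogonal}
We have
\[
\|u_Au_B\|_2^2\lesssim\sum_{j=1}^N\sum_{\si\in\cD_j}\big(\|v_\si P_\si f\|_2^2+\|v_\si T_\si f\|_2^2\big).
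\]
\end{lemma}

\begin{proof}
Let $\si\in\cD_j$. Take $\xi$ in the Fourier support of $P_\si f$ or $T_\si f$, take $\xi'$ in that of $v_\si$, and put $\zeta=\xi+\xi'$. Then $|\zeta_1-2c_\si|\le8\cdot2^{-j}$. Since $1\le h''\le2$ and $\rho(\xi),\rho(\xi')>0$,
\[
\zeta_2-2h(\zeta_1/2)\sim\rho(\xi)+\rho(\xi')+|\xi_1-\xi_1'|^2 .
\]
The hypothesis $\max A\le\min B$ gives $\rho(\xi')\lesssim\rho(\xi)$, so all three terms are $O(4^{-j})$. In the case of $P_\si$ we have $\rho(\xi)\sim4^{-j}$. In the case of $T_\si$ we have $|\xi_1-\xi_1'|\ge2^{-j}$. In both cases $\zeta_2-2h(\zeta_1/2)\sim4^{-j}$.

Thus $\zeta$ determines $j$, and then $\si$, up to boundedly many choices. The lemma follows from \eqref{telescope} and Plancherel's theorem.
\end{proof}

\subsection{Parabolic rescaling and the proof of Proposition \ref{blocks}}

Fix $\si\in\cD_j$ and make the affine change of frequency variables
\[
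\xi_1=c_\si+2^{-j}\eta_1,\qquad\xi_2=h(c_\si)+2^{-j}h'(c_\si)\eta_1+4^{-j}\eta_2 .
\]
Then $\rho(\xi)=4^{-j}(\eta_2-h_\si(\eta_1))$, where
\[
h_\si(\eta_1)=4^j\big(h(c_\si+2^{-j}\eta_1)-h(c_\si)-2^{-j}h'(c_\si)\eta_1\big)
\]
is a phase with $h_\si(0)=h_\si'(0)=0$. In physical space, this amounts to a modulation and a linear change of variables. It preserves $L^\infty$ norms, and it multiplies all terms of \eqref{bounded-esti} by the same Jacobian.

In the new variables, the multiplier of $P_\si$ is supported in a fixed disc and bounded in $C^6$. Its kernel therefore has bounded $L^1$ norm, and
\begin{equation}\label{parallel}
\|v_\si P_\si f\|_2^2\lesssim\|v_\si\|_2^2 .
\end{equation}

The operator $T_\si$ vanishes unless $n:=\max A-2j\ge0$. In that case it becomes an operator $T$ as in Proposition \ref{weighted}, with one of two fixed functions $\psi$. The Fourier support of $v_\si$ becomes a subset of
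\[
\{|\eta_1|\le1/2,\ 0\le\eta_2-h_\si(\eta_1)\le2^{1-n}\},
\]
again because $\min B\ge\max A$. Let $f_\si=\vp(2^{j-2}(D_1-c_\si))f$. Then $T_\si f=T_\si f_\si$ and $\|f_\si\|_\infty\lesssim1$. Corollary \ref{bounded} gives
\begin{equation}\label{transverse}
\|v_\si T_\si f\|_2^2\lesssim(\log\Ga)^2\|v_\si\|_2^2+\Ga^{-2}\big(\|f_\si\|_2^2+\|v_\si\|_4^4\big).
\end{equation}

It remains to sum over $\si\in\cD_j$. By Plancherel's theorem,
\[
\sum_\si\|v_\si\|_2^2=\|u_B\|_2^2,\qquad\sum_\si\|f_\si\|_2^2\lesssim\|f\|_2^2 .
\]
Rubio de Francia's inequality \cite{RdF} states that $\|(\sum_\si|\Id_\si(D)g|^2)^{1/2}\|_{L^4(\ZR)}\lesssim\|g\|_{L^4(\ZR)}$ for any family of disjoint intervals. Applied in the variable $x$, it gives
\[
\sum_\si\|v_\si\|_4^4\le\Big\|\Big(\sum_\si|v_\si|^2\Big)^{1/2}\Big\|_4^4\lesssim\|u_B\|_4^4 .
\]
Insert \eqref{parallel} and \eqref{transverse} into Lemma \ref{orthogonal} and sum over the $N$ values of $j$. This proves \eqref{blocks-esti}. \qed

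\section{Summing the blocks and concluding the proofs}

\subsection{Proof of Theorem \ref{model}}

For disjoint sets $B$, Plancherel's theorem gives $\sum_B\|u_B\|_2^2\lesssim\|f\|_2^2$. Apply Proposition \ref{blocks} with $\Ga=C_*N$, where $C_*$ is a large constant, and sum over at most $N$ blocks.

Taking $A=B=\{k\}$, and then $A=K^-$ and $B=K^+$, we obtain for $C_*$ sufficiently large
\[
Y_0^2\le CN(\log N)^2\|f\|_2^2+\frac{Y_0^2}{16N},\qquad
X_l^2\le CN(\log N)^2\|f\|_2^2+\frac{Y_{l-1}^2}{16N}.
\]
Since $Y_0$ is finite, the first inequality gives $Y_0\lesssim N^{1/2}\log N\|f\|_2$. The second, combined with Lemma \ref{bisect}, gives
\[
Y_l\le(1+N^{-1/2})Y_{l-1}+C'N^{1/2}\log N\|f\|_2 .
\]
As $(1+N^{-1/2})^{\log_2N}$ is bounded, iteration yields
\[
\|u\|_4^2=Y_{\log_2N}\lesssim N^{1/2}(\log N)^2\|f\|_2 .
\]
This proves Theorem \ref{model}, and with it Theorem \ref{L4}. \qed

\subsection{Proof of Theorem \ref{main}}

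Let $2<p<4$. Real interpolation between the $L^2$ bound and the $L^{4,1}\to L^4$ bound, with parameter $4\al_p$, shows that every multiplier \eqref{class} satisfies
\begin{equation}\label{Lp}
\|m\|_{M_p}\lesssim_pN^{\al_p}(\log N)^{4\al_p}.
\end{equation}
By duality, this holds for all $4/3<p<4$.

Choose a smooth $\chi$ supported in $[1/4,1]$ with $\sum_{k\in\ZZ}\chi(2^kr)=1$ for $r>0$. Up to a term that is uniformly smooth and compactly supported,
\[
m_\la(\xi)=\sum_{k\ge1}2^{-k\la}a_k\big(2^k(1-|\xi|)\big),\qquad a_k(r)=\chi(r)r^\la(2-2^{-k}r)^\la .
\]
The $a_k$ are uniformly bounded in $C^{10}$. For $\nu\ge0$, the terms with $\nu<k\la\le\nu+1$ add up to $O(2^{-\nu})$ times a multiplier \eqref{class} with $N\sim(\nu+1)/\la$. Summing \eqref{Lp} over $\nu$ gives the upper bound.

For the lower bound, let $\chi_0$ be as in \eqref{annulus} and put
\[
g(r)=\chi_0(2^k(1-r)),\qquad g_\la(s)=\frac1{\Ga(1-\la)}\int_s^\infty(\tau-s)^{-\la}g''(\tau)\,d\tau ,
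\]
where $\Ga(\cdot)$ now denotes the Gamma function. By the semigroup law for fractional integrals,
\[
g(|\xi|^2)=\frac1{\Ga(1+\la)}\int_0^\infty m_\la(\xi/\sqrt s)\,s^\la g_\la(s)\,ds .
\]
The function $g_\la$ vanishes for $s\ge2$. Scaling and integration by parts give
\[
|g_\la(s)|\lesssim2^{k(1+\la)}(1+2^k|s-1|)^{-2},
\]
uniformly for $0<\la\le1/2$. Multiplier norms are invariant under dilation, so \eqref{annulus} yields $k^{\al_p}\lesssim2^{k\la}\|m_\la\|_{M_p}$. Take $k=\lceil1/\la\rceil$. \qed

\subsection{Proof of Corollary \ref{log-cor}}

We have
\[
\gamma_\be=\frac1{\Ga(\be)}\int_0^\infty e^{-\la}\la^{\be-1}m_\la\,d\la .
\]
For $\la>1/2$, the multiplier $m_\la$ is an average of dilates of $m_{1/2}$ with respect to a probability measure, so its norm is bounded. By Theorem \ref{main}, the integral converges in $M_p$ if $\be>\al_p$.

Conversely, suppose $\gamma_\be\in M_p$. Let $k$ be large, let $\de=2^{-k}$, and let $g$ be as above. Put $U(y)=(1-\log y)^{-\be}$, so that $\gamma_\be(\xi)=\int_0^1\Id_{\{|\xi|^2<1-y\}}U'(y)\,dy$. Then
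\begin{equation}\label{subordination}
-\int g'(s)\gamma_\be(\xi/\sqrt s)\,ds=\int_0^1g\Big(\frac{|\xi|^2}{1-y}\Big)U'(y)\,dy ,
\end{equation}
and the left side has $M_p$ norm $O(1)$.

Call a function of $r=|\xi|^2$ a $j$-bump if it is supported in $|r-1|\lesssim2^{-j}$ and its $\nu$-th derivative is $O(2^{j\nu})$ for $\nu\le10$. If $j$ is bounded, its kernel has bounded $L^1$ norm. Otherwise a small dilation turns it into a constant multiple of a multiplier \eqref{class} with $N\le j+O(1)$. Hence for $j\le k$ its $M_p$ norm is $O(H)$, where $H=k^{\al_p}(\log k)^{4\al_p}$. Now split the right side of \eqref{subordination} into three parts.

\begin{enumerate}
\item For $y\le\de/k$, the function $g(r/(1-y))-g(r)$ is $1/k$ times a $k$-bump. This range contributes $U(\de/k)g(|\xi|^2)$, with an error of norm $O(k^{-\be-1}H)$.
\item The range $\de/k<y\lesssim\de$ has $U'$-mass $O(k^{-\be-1}\log k)$. It contributes a multiplier of norm $O(k^{-\be-1}H\log k)$.
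\item Decompose the rest by smooth cutoffs $\vartheta_j$ to $y\sim2^{-j}$, with $0\le j\le k$. After the substitution $s=r/(1-y)$, the $j$-th piece is
\[
\int g(s)\,(\vartheta_jU')(1-r/s)\,rs^{-2}\,ds .
\]
This is $2^{j-k}(1+j)^{-\be-1}$ times a $j$-bump. These pieces have total norm $O(k^{-\be-1}H)$.
\end{enumerate}

By \eqref{annulus}, the main term in (1) has norm $\gtrsim k^{\al_p-\be}$, and the other terms are $o(k^{\al_p-\be})$. Letting $k\to\infty$ shows that $\be\ge\al_p$. \qed

\subsection{Proof of Corollary \ref{torus-cor}}

Let $t\le R$ and $n_0=\lfloor t^2\rfloor+1$. Take a smooth $\vartheta$ that vanishes on $(-\infty,1/2]$ and equals $1$ on $[1,\infty)$, and put $m(\xi)=\vartheta(n_0(1-|\xi|^2))$. For $n\in\ZZ^2$ we have $m(n/\sqrt{n_0})=\Id_{\{|n|\le t\}}$.

The partition $\chi$ writes $m$ as a uniformly smooth, compactly supported function plus a constant multiple of a multiplier \eqref{class} with $N\lesssim\log R$. By de Leeuw's theorem \cite{dL}, the restriction of a continuous multiplier to $\ZZ^2$ has no larger norm on $L^p(\ZT^2)$. So \eqref{Lp} gives the upper bound in \eqref{lebesgue}.

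For the lower bound, take $2^k\sim R^{1/2}$, and let $\mathcal K$ be the kernel of $g(4|D|^2/R^2)$ on $\ZR^2$. On the torus, this multiplier acts as $-\int g'(s)S_{R\sqrt s/2}\,ds$. Its norm there is $O(\sup_{t\le R}\|S_t\|)$.

Integration by parts shows that the kernel of $g(|D|^2)$ is $O(2^{-k}(1+2^{-k}|z|)^{-10})$. Hence $\int_{|z|>1}|\mathcal K|\lesssim1$. By decomposing the plane into unit squares, the norm of convolution with $\mathcal K\Id_{\{|z|\le1\}}$ on $L^p(\ZR^2)$ is dominated by its norm on $L^p(\ZT^2)$. Therefore \eqref{annulus} gives $k^{\al_p}\lesssim1+\sup_{t\le R}\|S_t\|$. Since $\|S_t\|\ge1$, this is the lower bound.

By Jackson's theorem, $\|S_tf-f\|_p\lesssim\|S_t\|\,\om_p(f,1/t)$ for $t\ge1$. This proves convergence when $\be>\al_p$.

Finally let $0<\be<\al_p$, and consider the Banach space with norm
\[
\|f\|_p+\sup_{\de\le1/2}(\log1/\de)^\be\om_p(f,\de).
\]
By Bernstein's inequality, a trigonometric polynomial $P$ of degree $O(R)$ has norm $O((\log R)^\be\|P\|_p)$ in this space. Such polynomials suffice to test $\|S_t\|$ for $t\le R$, since a function may be replaced by its de la Vall\'ee-Poussin mean. By \eqref{lebesgue}, the operators $S_t$ are not uniformly bounded from this space to $L^p$. The uniform boundedness principle provides an $f$ in the space with $\sup_t\|S_tf\|_p=\infty$. \qed

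\section{Ending remark: What remains open}\label{ending}

The power $N^{1/4}$ in Theorem \ref{L4} cannot be lowered, because interpolation would then contradict the lower bound in Theorem \ref{main}. The extra factor $\log N$ has two sources, each contributing $(\log N)^{1/2}$. They are the levels $\La_i$ in Corollary \ref{bounded} and the levels $l$ of the bisection. Removing both would give $\|m_\la\|_{M_p}\sim\la^{-\al_p}$ exactly.

For the maximal operator of \cite{LW}, Theorem \ref{main} supplies only the lower bound $\la^{-\al_p}$. Lemma \ref{orthogonal} uses that both factors have frequencies near one fixed circle, and it does not survive a supremum in $t$. We do not know whether the critical order $\al_p$ of Corollary \ref{log-cor} is also critical for almost everywhere convergence in $L^p$ when $3/2<p<2$.

\end{document}
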